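\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}

\newcommand{\fp}{\mathbb F_p}
\newcommand{\fpp}{\mathbb F_{p^2}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[SIMULTANEOUS STRONG APPROXIMATION]{MARKOFF SURFACES AND SIMULTANEOUS STRONG APPROXIMATION}
\author{Claude}
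\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

This paper determines the permutation group generated by the Vieta involutions on the Markoff surface modulo every prime $p\ge5$. For $p>300$ it also treats the other level sets of the Markoff cubic, and it shows that all of these actions are independent of one another. The main theorem of Bourgain, Gamburd and Sarnak \cite{BGS16} is about moving one point, on one surface, modulo one prime. Here many points, on many surfaces, are moved modulo many primes at once.

We begin with the notation. Let $X_k(p)$ be the set of solutions in $\fp^3$ of
\begin{equation}\label{surface}
x^2+y^2+z^2-xyz=k .
\end{equation}
For $k=0$ this is Markoff's equation with the coordinates multiplied by $3$. The level $k=4$, which is the Cayley cubic, is excluded throughout. Let $\Lambda$ be the group generated by the Vieta involutions $R_1,R_2,R_3$, where $R_3(x,y,z)=(x,y,xy-z)$, and let $\Gamma$ be generated by $\Lambda$ and the permutations of the coordinates. The commutator subgroup $\Lambda'$ has index at most $48$ in $\Gamma$.

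It is proved in \cite{BGS16} that for large $p$ one $\Gamma$-orbit contains all but $p^{\ve}$ points of $X_0^*(p)=X_0(p)\setminus\{0\}$; the bound was sharpened in \cite{KMSV20}. Chen \cite{Che24} showed that $X_0^*(p)$ is a single orbit for large $p$, and a threshold was computed in \cite{EFLMT23}. Jabara \cite{Jab26} has given a computer-assisted proof for all $p\ge5$. For general $k$ and large $p$, the trace triples in $X_k(p)$ of generating pairs of $\SL_2(\fp)$ form a single orbit, by work of Chen \cite{Che26} and Kingsbury-Neuschotz \cite{KN26}; see also \cite{Mar25} and \cite{Jia26}.

Beyond transitivity lies Sarnak's question, recorded in \cite{CGMP20}, of which permutation group $\Gamma$ induces on $X_0^*(p)$. There is one visible constraint: $\Lambda$ commutes with the group $V\cong(\Z/2\Z)^2$ that changes the signs of two coordinates. We call the $V$-orbits \emph{classes}.

\begin{conjecture}[\cite{CGMP20}, \cite{MP18}]\label{conj}
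For every prime $p\ge5$, the group induced by $\Gamma$ on $X_0^*(p)/V$ contains the alternating group.
\end{conjecture}

Meiri and Puder \cite{MP18} deduced this from transitivity when $p\equiv1\pmod4$. Using the classification of finite simple groups, they also proved it for a set of density one among the primes $p\equiv3\pmod 4$. For $p\le47$ it was checked by computer in \cite{CGMP20}.

Suppose that $V$ acts freely on a finite set $Z$, and put $Y=Z/V$. The permutations of $Z$ commuting with $V$ form the wreath product $V^Y\rtimes\Sym(Y)$. Its commutator subgroup is
\[
\mathcal A(Z)=V_0^Y\rtimes\Alt(Y),
\]
where $V^Y_0$ consists of the functions $Y\to V$ with sum zero. On an invariant set $Z$ of this kind, $\Lambda'$ can induce nothing larger than $\mathcal A(Z)$. Our main result says that there is no other constraint. Call $(p,k)$, with $k\in\fp$, \emph{admissible} if $k=0$ and $p\ge5$, or if $k\ne4$ and $p>300$.

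\begin{theorem}\label{t1}
For each admissible $(p,k)$ there is a $\Gamma$-orbit $X_k^*(p)\subset X_k(p)$ on which $V$ acts freely, which omits at most $338$ points, and which omits only the origin if $k=0$. For every finite set $\mathcal S$ of admissible pairs, the image of $\Lambda'$ in $\prod_{(p,k)\in\mathcal S}\Sym(X_k^*(p))$ is
\[
\prod_{(p,k)\in\mathcal S}\mathcal A\big(X_k^*(p)\big).
\]
\end{theorem}

For example, choose in each $X_k^*(p)$ two lists of equal length, each consisting of points from distinct classes and leaving at least two classes unused. Then a single word in $R_1,R_2,R_3$ takes the first list to the second for all $(p,k)\in\mathcal S$ at once. Together with \cite{Che26}, the theorem also gives a rank two counterpart of Gilman's theorem \cite{Gil77}. For large $p$, the group induced by $\Out(F_2)$ on the normal subgroups of $F_2$ with quotient $\mathrm{PSL}_2(\fp)$ contains the product of the alternating groups of its orbits.

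For the Markoff surface itself we obtain a complete answer to Sarnak's question.

\begin{theorem}\label{t2}
Let $p\ge5$ and $Y=X_0^*(p)/V$. The group induced by $\Lambda$ on $X_0^*(p)$ is $V_0^Y\rtimes\Alt(Y)$ if $p\equiv3\pmod 8$, and $V_0^Y\rtimes\Sym(Y)$ otherwise. It has index $6$ in the group induced by $\Gamma$. In particular Conjecture \ref{conj} holds.
\end{theorem}

The proofs use neither the classification of finite simple groups nor the transitivity theorems quoted above. The only computer input is that of \cite{CGMP20}, for the seven primes $p\equiv3\pmod4$ with $7\le p\le47$.

The paper is arranged as follows; the chess terms are borrowed from \cite{BGS16}. The obstacle in that work is that a rotation may have short orbits on its conic section. In Section \ref{s2} we adjoin to $\Gamma$ some \emph{extra moves}. They normalize a subgroup of $\Gamma$ of index at most two, and they sweep out all but a bounded number of the conics, whatever the order of the rotation. Since the alternating group is simple, it is enough to find it inside the enlarged group.

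The game is then played with pairs of points. In Section \ref{s3}, the \emph{endgame}, we connect the pairs in which one point lies on a hyperbola and the other on an ellipse. In Section \ref{s4}, the \emph{middle game}, every pair of distinct classes is brought to such a position. The use of the coprime lengths of hyperbolas and ellipses, and of Weil's bound to compare types along a conic, comes from \cite{MP18}.

Section \ref{s5}, the \emph{opening}, takes place in characteristic zero. The extra moves are elements of $\Gal(\overline\Q/\Q)$ acting on the fundamental group of the punctured Tate curve, and we compute them in terms of Jacobi sums. The link between such Galois actions and Jacobi sums goes back to Ihara \cite{Iha86}. Chen \cite{Che26} uses the same degeneration, and a choice of place above $p$, to bound the sizes of orbits from below. The two theorems are proved in Section \ref{s6}.

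\section{Preliminaries}\label{s2}

Fix $p\ge5$ and let $\chi$ be the Legendre symbol. Put $\Omega=\bigcup_{k\ne4}X_k(p)$ and $Y_k=X_k(p)/V$, and write $[x,y,z]$ for a class. Let $\Gamma^+\lhd\Gamma$ consist of the products of an even number of Vieta involutions and transpositions.

\subsection{The conic sections}
We follow \cite[\S2]{BGS16}. The rotation
\[
\rot(x,y,z)=(x,z,xz-y)
\]
lies in $\Gamma^+$, and together with the permutations of the coordinates it generates $\Gamma$. On the plane with first coordinate $x=\lambda+\lambda^{-1}$ it is linear, with eigenvalues $\lambda^{\pm1}$. For $x\ne\pm2$, the \emph{type} of $x$ is $e=\chi(x^2-4)$; we say that $x$ is \emph{hyperbolic} if $e=1$ and \emph{elliptic} if $e=-1$. Then $\lambda$ lies in the cyclic group
\[
T_e=\{h\in\fpp^*:h^{p-e}=1\}.
\]

Call $x$ \emph{regular} for the level $k$ if $x^2\ne4,k$. In this case
\[
\kappa=\kappa(x)=\frac{x^2-k}{x^2-4}\ne0,1,
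\]
and the points of $X_k(p)$ with first coordinate $x$ are
\begin{equation}\label{param}
\Big(x,\ t+\frac{\kappa}{t},\ \lambda t+\frac{\kappa}{\lambda t}\Big).
\end{equation}
Here $t$ runs over a coset of $T_e$: we have $t\in\fp^*$ if $e=1$, and $t^{p+1}=\kappa$ if $e=-1$. The rotation multiplies $t$ by $\lambda$. Replacing $\lambda$ by $\lambda^{-1}$ replaces $t$ by $\kappa/t$. Changing the sign of $t$ or of $\lambda$ does not change the class. If $x\ne0$, the set $C_k(x)$ of classes in $Y_k$ with first coordinate $\pm x$ is parametrized by $\pm t$ and has $(p-e)/2$ elements.

\subsection{The extra moves}
Let $N=p^2-1$ and $K=\Q(e^{2\pi i/N})$, and fix a prime $\mathfrak p$ of $K$ above $p$. Its residue field is $\fpp$, and reduction identifies the complex $N$-th roots of unity with $\fpp^*$. In this way an element of $\fpp^*$ has a real and an imaginary part. Fix a generator $g$ of $\fpp^*$. Then $\rho_e=g^{1+ep}$ generates $T_e$.

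For regular $x$, put $\mu=\lambda^2$ and write $k-2=\nu+\nu^{-1}$. Since $x^2-2=\mu+\mu^{-1}$, we have
\begin{equation}\label{reg}
\mu\ne1,\qquad\nu\ne1,\qquad\mu\ne\nu^{\pm1}.
\end{equation}
For such pairs define
\[
\ve(\mu,\nu)=\begin{cases}-\sgn(\im\mu)&\text{if }\re\mu>\re\nu,\\ 0&\text{if }\re\mu<\re\nu.\end{cases}
\]
In the first case $\ve=\pm1$. Note that $\ve$ changes sign when $\mu$ is inverted, and is unchanged when $\nu$ is inverted. The following is proved in Section \ref{s5}.

\begin{proposition}\label{moves}
For each $j\in(\Z/N\Z)^*$ there is a permutation $\iota_j$ of $\Omega$ such that:
\begin{enumerate}
\item $\iota_j$ normalizes $V$ and the group induced by $\Gamma^+$;
\item $\iota_j$ preserves the level and the first coordinate;
\item if $x$ is regular of type $e$, then $\iota_j$ acts on the points \eqref{param} by
\[
t\mapsto\pm\rho_e^{\,\ve(\mu^j,\nu^j)}\,t .
\]
\end{enumerate}
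\end{proposition}

Let $G$ be the group of permutations of $\Omega/V$ generated by $\Gamma$ and the $\iota_j$. The image of $\Gamma^+$ is normal in $G$.

Call $x$ \emph{good} for the level $k$ if it is regular and $\ve(\mu^j,\nu^j)\ne0$ for some $j$, and \emph{bad} otherwise. The value $0$ is always bad. If $x$ is good of type $e$, then the corresponding $\iota_j$ permutes $C_k(x)$ in one cycle. So does $\iota_j^{(p+e)/2}$, because $(p-1)/2$ and $(p+1)/2$ are coprime. This gives the following.

\begin{lemma}\label{sweep}
Let $x$ be good for $k$, of type $e$. Some element of $G$ permutes $C_k(x)$ in one cycle and fixes every class, of any level, whose first coordinate is regular of type $-e$.
\end{lemma}

\begin{lemma}\label{bad}
If $k=0$, every regular $x$ is good. For any $k\ne4$, a bad $x$ satisfies
\[
x^2\in\{0,\ 1,\ 2,\ 4,\ k,\ (3\pm\sqrt5)/2\}.
\]
Thus there are at most $13$ bad values of $x$, and at most $7$ up to sign.
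\end{lemma}

\begin{proof}
If $k=0$ then $\nu=-1$ and $\re\mu>\re\nu$. In general let $x$ be regular and bad, so that $\re\mu^j<\re\nu^j$ for all $j$. In $K$,
\[
|1-\mu|^2=(2-\nu-\nu^{-1})+(\nu+\nu^{-1}-\mu-\mu^{-1})
\]
is then a sum of two totally positive algebraic integers $u$ and $v$. Since $u+v\ge2\sqrt{uv}$ and $uv$ has norm at least $1$, the conjugates of $|1-\mu|^2$ have geometric mean at least $2$. Let $d$ be the order of $\mu$. This mean is $\ell^{2/\varphi(d)}$ if $d$ is a power of a prime $\ell$, and is $1$ otherwise. Hence $d\in\{2,3,4,5\}$, and $x^2=2+\mu+\mu^{-1}$ is on the list.
\end{proof}

\subsection{Incidence of the conic sections}
Say that $x$ and $y$ are \emph{incident} if $(x,y,z)\in X_k(p)$ for some $z$. For regular $x$ this means that
\[
\Delta(x,y)=(x^2-4)\big(y^2-4\kappa(x)\big)
\]
is a square or zero.

\begin{lemma}\label{inc1}
Let $p>300$ and $e=\pm1$, and let $x_1,x_2$ be regular. There is a good $y$ of type $e$ incident to both.
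\end{lemma}

\begin{proof}
We may assume $x_1^2\ne x_2^2$, replacing $x_2$ by another regular value if necessary. Then $\kappa(x_1)\neq\kappa(x_2)$, and $y^2-4$, $\Delta(x_1,y)$, $\Delta(x_2,y)$ are squarefree, pairwise coprime quadratics in $y$. By Weil's bound, the sum of $\chi$ over the values of a squarefree polynomial of even degree $d$ has modulus at most $(d-2)\sqrt p+1$. Hence
\[
\sum_{y\in\fp}\big(1+e\chi(y^2-4)\big)\prod_{i=1}^2\big(1+\chi(\Delta(x_i,y))\big)\ge p-10\sqrt p-7>104 .
\]
The bad values of $y$ contribute at most $8\cdot13=104$.
\end{proof}

On the Markoff surface we need to reach smaller primes. Let $k=0$ and $p\equiv3\pmod4$. Since $-1$ is not a square, no nonzero point has a coordinate $0$ or $\pm2$. So every coordinate that occurs is good. Up to sign there are $r=(p-3)/4$ good values of each type, and $X_0^*(p)$ has $rp$ classes.

\begin{lemma}\label{inc2}
Let $k=0$, $p\equiv3\pmod4$ and $p\ge43$. For any $e,e'=\pm1$, the bipartite incidence graph between the good values of type $e$ and those of type $e'$, taken up to sign, is connected.
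\end{lemma}

\begin{proof}
Put $s=4/x^2$ and $s'=4/y^2$. The two sides become $S_e$ and $S_{e'}$, where $S_e=\{s:\chi(s)=1,\ \chi(1-s)=e\}$. The vertices $s,s'$ are adjacent unless $\chi(1-s-s')=-1$. For $s\ne0,1$ the indicator function of $S_e$ is $\frac14(1+\chi(s))(1+e\chi(1-s))$. Expanding, and removing the terms $s=0,1$, we find for $s'\in S_{e'}$ that
\[
4\sum_{s\in S_e}\chi(1-s-s')=3-e-(1+e)e'+e\sum_{s\in\fp}\chi\big(s(1-s)(1-s-s')\big).
\]
By Hasse's bound this is at least $-2\sqrt p$. So every vertex has degree at least $d=\frac12(r-\frac12\sqrt p)>0$.

If the graph is disconnected, there are partitions $S_e=E_1\sqcup E_2$ and $S_{e'}=E_1'\sqcup E_2'$, with all parts of size at least $d$, and with no edges from $E_1$ to $E_2'$ or from $E_2$ to $E_1'$. For nonadjacent $s,s'$, the number $s+(s'-1)$ is a nonzero square. Hanson and Petridis \cite{HP21} proved that $|E||E'|\le(p-1)/2$ whenever $E+E'$ consists of nonzero squares. Therefore
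\[
\big(d(r-d)\big)^2\le|E_1||E_2||E_1'||E_2'|\le\Big(\frac{p-1}2\Big)^2 .
\]
As $d(r-d)=(r^2-p/4)/4$, this gives $(p-1)(p-41)\le0$, a contradiction.
\end{proof}

\section{Endgame}\label{s3}

In this section and the next, $k$ and $k'$ are two levels, possibly equal, and we are in one of two cases:
\begin{itemize}
\item[(I)] $p>300$;
\item[(II)] $k=k'=0$, $p\equiv3\pmod4$ and $p\ge59$.
\end{itemize}

The group $G$ contains the permutations of the coordinates. By Lemma \ref{sweep}, together with Lemma \ref{inc1} or \ref{inc2}, the classes in $Y_k$ that have a good coordinate lie in one $G$-orbit. We denote it by $Y_k^*$, and its preimage in $X_k(p)$ by $X_k^*(p)$. In case (II) this agrees with the earlier notation. In case (I), Lemma \ref{bad} gives
\begin{equation}\label{size}
|X_k(p)\setminus X_k^*(p)|\le2\cdot13^2=338,\qquad|Y_k^*|\ge\frac{(p-13)(p-1)}4 .
\end{equation}
Since $\Gamma$ and the $\iota_j$ normalize $V$, all classes in $Y_k^*$ have the same size. A point with a nontrivial stabilizer in $V$ is a permutation of $(\pm\sqrt k,0,0)$, and so has no good coordinate. Hence $V$ acts freely on $X_k^*(p)$.

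Call $(P,Q)\in Y_k^*\times Y_{k'}^*$ \emph{mixed} if the first coordinates of $P$ and $Q$ are good for their levels and have opposite types.

\begin{proposition}\label{end}
All mixed pairs in $Y_k^*\times Y_{k'}^*$ lie in one $G$-orbit.
\end{proposition}

\begin{proof}
By Lemma \ref{sweep}, the orbit of a mixed pair with first coordinates $(x,x')$ contains $C_k(x)\times C_{k'}(x')$.

In case (I), take two mixed pairs with first coordinates $(x_1,x_1')$ and $(x_2,x_2')$. Lemma \ref{inc1} gives a good hyperbolic $y$ incident to $x_1$ and $x_2$ at level $k$, and a good elliptic $y'$ incident to $x_1'$ and $x_2'$ at level $k'$. Both orbits contain a pair with second coordinates $(y,y')$. After a transposition, both contain $C_k(y)\times C_{k'}(y')$, so they coincide.

In case (II), let $(P,Q)$ be mixed, and let $-e$ and $-e'$ be the types of the first two coordinates of $Q$. Let $W$ be the set of classes in $Y_0^*$ whose first coordinate has type $e$ or whose second has type $e'$. Then $P\in W$. By Lemmas \ref{sweep} and \ref{inc2}, $W$ lies in one orbit of the stabilizer of $Q$. At least $r(p-1)/2$ classes of $W$ have first coordinate of type $e$. By Lemma \ref{inc2}, at least $r$ have first coordinate of type $-e$. So $|W|>rp/2=|Y_0^*|/2$. As $G$ is transitive on $Y_0^*$, the orbit of $(P,Q)$ contains more than half of all pairs. Only one orbit can do so.
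\end{proof}

\section{Middle Game}\label{s4}

The rotation turns two conics by unrelated amounts $\lambda$ and $\lambda'$. An extra move turns two conics of the same type by the same amount, up to direction, unless it fixes one of them. This is what allows us to compare them by a character sum of bounded degree.

\begin{proposition}\label{middle}
Every $G$-orbit $O\subset Y_k^*\times Y_{k'}^*$, other than the diagonal when $k=k'$, contains a mixed pair.
\end{proposition}

\begin{proof}
Suppose that $O$ contains no mixed pair. Then, for any pair in $O$, corresponding coordinates which are both good have the same type. We show that $O$ is the diagonal.

First, $O$ contains a pair $(P,Q)$ whose first coordinates $x,x'$ are good, with $x$ elliptic. This is clear in case (II). In case (I), at most $p+1$ classes of a given level share a first coordinate $\pm x$, so $|Y_k^*|\le(p+1)^2/2$. There are $(p-1)/2$ elliptic values. Hence at least $(p-27)(p+1)/8$ classes, which is more than a fifth of $Y_k^*$, have a good elliptic first coordinate. At most $7(p+1)$ classes of $Y_{k'}^*$ have a bad first coordinate, and by \eqref{size} this is less than a tenth of them. Each projection of $O$ is onto and has fibres of constant size, so the pair exists.

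It follows that $x'$ is elliptic too. By Lemma \ref{sweep} and its proof, a power of a suitable $\iota_j$ moves $Q$ anywhere on its conic while keeping $P$ on its own. So we may assume that the second coordinate of $Q$ is good.

Let $\lambda,\kappa,t$ and $\lambda',\kappa',t'$ be the parameters of $P$ and $Q$ in \eqref{param}. Choose $j$ with $\ve(\mu^j,\nu^j)\ne0$. After inverting $\lambda$ or $\lambda'$ if necessary, we have $\ve(\mu^j,\nu^j)=1$, and the corresponding exponent $\ve'$ for $Q$ is $0$ or $1$. Put
\[
y(h)=th+\frac{\kappa}{th},\qquad y'(h)=t'h+\frac{\kappa'}{t'h}.
\]
Applying the powers of $\iota_j$, we find for each $h\in T_{-1}$ a pair in $O$ with second coordinates $\pm y(h)$ and $\pm y'(h^{\ve'})$. Consider
\[
S=\sum_{h\in T_{-1}}\chi\Big(\big(y(h)^2-4\big)\big(y'(h^{\ve'})^2-4\big)\Big).
\]
A term equals $1$ unless one of the two coordinates is bad. Each of $y,y'$ takes any value at most twice, so there are at most $52$ exceptions in case (I), and none in case (II). Thus $S\ge p-103$ in case (I) and $S=p+1$ in case (II). In both cases
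\begin{equation}\label{large}
S>7\sqrt p+1 .
\end{equation}

The group $T_{-1}$ is the set of rational points of a smooth projective conic over $\fp$, on which $y$ and $y'$ are functions defined over $\fp$. Because $\kappa,\kappa'\ne0,1$, each of $y^2-4$ and $y'^2-4$ has four simple zeros, and double poles at $h=0,\infty$. Parametrizing the conic turns $S$ into the sum over $\mathbb P^1(\fp)$ of $\chi$ of a binary form of degree $4$ or $8$. By Weil's bound, \eqref{large} forces this form to be a constant times a square. Hence $\ve'=1$, and
\begin{equation}\label{prop}
y'(h)^2-4=c\,\big(y(h)^2-4\big)
\end{equation}
identically in $h$, for some $c\in\fp^*$.

Since $S>0$, we have $c=c_0^2$ with $c_0\in\fp$. The coefficients of $h^2$ in \eqref{prop} give $t'=\pm c_0t$, and so $\kappa'=t'^{\,p+1}=c\kappa$. The constant terms give $2\kappa'-4=c(2\kappa-4)$. Therefore $c=1$, $\kappa'=\kappa$ and $t'=\pm t$.

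Now that $\ve'=1$ is known, the same argument applies to the pair $(\rot P,\rot Q)$, whose parameters are $\lambda t$ and $\lambda't'$. It gives $\lambda't'=\pm\lambda t$, so $\lambda'=\pm\lambda$. By \eqref{param}, $P=Q$.
\end{proof}

Propositions \ref{end} and \ref{middle} give the following.

\begin{corollary}\label{two}
In cases {\rm(I)} and {\rm(II)}, $G$ is doubly transitive on $Y_k^*$. In case {\rm(I)} it is transitive on $Y_k^*\times Y_{k'}^*$ for $k\ne k'$.
\end{corollary}

\section{Opening}\label{s5}

In this section we prove Proposition \ref{moves}, for any $p\ge5$.

\subsection{The Galois action on triples}
We recall some standard facts about traces; see \cite{Mac69} and \cite[\S5]{Che24}. For $A,B\in\SL_2(\overline{\mathbb F}_p)$, the triple $(\tr A,\tr B,\tr AB)$ satisfies \eqref{surface} with $k=2+\tr[A,B]$. The pair is irreducible exactly when $k\ne4$, and it is then determined up to conjugacy by its triple. Every triple in $\fp^3$ comes from a pair in $\SL_2(\fp)$.

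Let $F$ be the free group on $a,b$, and $\widehat F$ its profinite completion. We may thus regard $\Omega$ as the set of absolutely irreducible representations $\widehat F\to\SL_2(\fp)$ up to equivalence. The group $\Out(\widehat F)$ acts on $\Omega$ continuously by precomposition. It normalizes $V$, which acts by twisting with the characters $\widehat F\to\{\pm1\}$.

The automorphisms sending $(a,b)$ to $(b,a)$, $(a^{-1},ab)$ and $(a,b^{-1})$ generate $\Out(F)\cong\mathrm{GL}_2(\Z)$ and have determinant $-1$. They induce two transpositions and $R_3$. So the subgroup $\Out^+(F)\cong\SL_2(\Z)$ induces the same permutations as $\Gamma^+$.

Let $U=\mathbb P^1\setminus\{0,1,\infty\}$, and let $\delta$ be the path along $(0,1)$ between the tangential base points $\overrightarrow{01}$ and $\overrightarrow{10}$. Paths are composed from right to left. The geometric fundamental group of $U$ at $\overrightarrow{01}$ is profinite free on the positive loops $\ell_0$ and $\ell_1$ about $0$ and $1$, the second being reached along $\delta$. For $\sigma\in\Gal(\overline\Q/\Q)$, let $\omega(\sigma)$ be the cyclotomic character and put
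\[
f_\sigma(\ell_0,\ell_1)=\delta^{-1}\sigma(\delta).
\]
This profinite word lies in the closed commutator subgroup \cite{Iha91}. We use the following description, due to Ihara and Nakamura, of the Galois action for the Tate curve.

\begin{theorem}[\cite{IN97}, \cite{Nak99}]\label{tate}
Let $\Gal(\overline\Q/\Q)$ act on $\overline{\Q((q))}$ through the coefficients of Puiseux series. For suitable free generators $a,b$ of the topological fundamental group of the punctured torus, the outer action of $\sigma$ on the geometric fundamental group $\widehat F$ of the punctured Tate curve is represented by
\begin{equation}\label{phi}
\Phi_\sigma:\quad a\mapsto a^{\omega(\sigma)},\qquad b\mapsto b\,f_\sigma(a,\,b^{-1}a^{-1}b).
\end{equation}
It takes $[a,b]$ to a conjugate of $[a,b]^{\omega(\sigma)}$.
\end{theorem}

We have put the base point at the node. The formula with base point at the puncture differs from \eqref{phi} by an inner automorphism, by the hexagon relation for $f_\sigma$. To read \eqref{phi} geometrically, view the degenerate fibre as $\mathbb P^1$ with $0$ and $1$ identified and with the puncture at $\infty$. There is a Galois invariant path $\eta$ through the node, from $\overrightarrow{10}$ to $\overrightarrow{01}$, which carries the loop about $1$ to the inverse of the loop about $0$. With $a=\ell_0$ and $b=\eta\delta$, one has $\ell_1=b^{-1}a^{-1}b$ and $\sigma(b)=bf_\sigma(\ell_0,\ell_1)$.

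The outer action factors through the fundamental group of the moduli stack of elliptic curves over $\Q$. The geometric fundamental group of this stack is a normal subgroup, and its image in $\Out(\widehat F)$ is the closure of $\Out^+(F)$; see \cite[\S2]{Che24}. Hence the permutation of $\Omega$ induced by $\Phi_\sigma$ has property (1) of Proposition \ref{moves}.

From now on $\sigma$ fixes $K$, so that $\omega(\sigma)\equiv1\pmod N$. The eigenvalues of an element of $\SL_2(\fp)$ are $N$-th roots of unity. So $\Phi_\sigma$ preserves $\tr A$ and $\tr[A,B]$, which is property (2).

\subsection{The action on a conic}
For $\alpha\in\fpp^*$, let $\mathcal K_\alpha$ be the Kummer sheaf on $\mathbb G_m$ over $K$, with coefficients in $\fpp$ and monodromy $\alpha$. If $\alpha,\beta,\alpha\beta\ne1$, then
\[
H^1_c\big(U_{\overline\Q},\ \mathcal K_\alpha(w)\otimes\mathcal K_\beta(1-w)\big)
\]
is a line. Let $J_{\alpha,\beta}:\Gal(\overline\Q/K)\to\fpp^*$ be the character by which the Galois group acts on it.

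\begin{lemma}\label{multiplier}
If $x$ is regular, $\Phi_\sigma$ acts on the points \eqref{param} by
\[
t\mapsto\pm\frac{J_{\mu^{-1}\nu^{-1},\,\mu}(\sigma)}{J_{\mu^{-1},\,\mu\nu^{-1}}(\sigma)}\;t .
\]
\end{lemma}

\begin{proof}
Represent the point by a pair $(A,B)$, conjugated so that $A=\mathrm{diag}(\lambda,\lambda^{-1})$. Then $t$ is the upper left entry of $B$. Put $A'=B^{-1}A^{-1}B$. By \eqref{phi}, the image of the point is represented by $(A,\,Bf_\sigma(A,A'))$. The pair $(A,A')$ has trace triple $(x,x,k-2)$. It is irreducible, because
\[
\tr[A,A']-2=(k-4)(k-x^2)\ne0.
\]
We shall realize it, up to scalars, as the monodromy of a sheaf defined over $K$.

Let $\alpha=\mu^{-1}\nu^{-1}$, $\beta=\mu\nu^{-1}$ and $\gamma=\nu$. By \eqref{reg}, none of $\alpha$, $\beta$, $\gamma$, $\alpha\gamma$, $\beta\gamma$, $\alpha\beta\gamma$ equals $1$. Let $\mathrm{pr}$ be the projection of the surface $w(1-w)(u-w)\ne0$ to the affine $u$-line, and set
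\[
\mathcal F=R^1\mathrm{pr}_!\big(\mathcal K_\alpha(w)\otimes\mathcal K_\beta(1-w)\otimes\mathcal K_\gamma(u-w)\big).
\]
By proper base change and Poincar\'e duality, the stalk at $u$ is the first homology of $\mathbb C\setminus\{0,1,u\}$ with these coefficients. For $u\in U$ it is the kernel of the surjection $\fpp^3\to\fpp$ given by $(\alpha-1,\beta-1,\gamma-1)$. Thus $\mathcal F|_U$ is lisse of rank two, and it is the reduction modulo $\mathfrak p$ of the hypergeometric local system given by Euler's integral; see \cite{DM86}. Let $M_0,M_1$ be the monodromies of $\ell_0,\ell_1$. The classical local exponents show that $M_0$, $M_1$ and $M_0M_1$ have eigenvalues
\[
\{1,\alpha\gamma\}=\{1,\mu^{-1}\},\qquad\{1,\beta\gamma\}=\{1,\mu\},\qquad\{\gamma,\alpha\beta\gamma\}=\{\nu,\nu^{-1}\}.
\]
So $(\lambda M_0,\lambda^{-1}M_1)$ is a pair in $\SL_2$ with trace triple $(x,x,k-2)$. In a suitable basis over $\overline{\mathbb F}_p$ we therefore have
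\[
M_0=\lambda^{-1}A,\qquad M_1=\lambda A'.
\]

Let $g_0$ and $g_1$ be the actions of $\sigma$ on the fibres of $\mathcal F$ at $\overrightarrow{01}$ and $\overrightarrow{10}$, the two fibres being identified by $\delta$. By the definition of the Galois action on paths, $f_\sigma(M_0,M_1)=g_1g_0^{-1}$. Scalars cancel in a word from the commutator subgroup, so
\begin{equation}\label{fg}
f_\sigma(A,A')=g_1g_0^{-1}.
\end{equation}
Moreover $g_iM_ig_i^{-1}=M_i^{\omega(\sigma)}=M_i$. Hence $g_0$ and $Bg_1B^{-1}$ commute with $A$, and are diagonal.

The stalks of $\mathcal F$ at $u=0$ and $u=1$ are lines, on which $\sigma$ acts by $\pm J_{\alpha\gamma,\beta}(\sigma)$ and $J_{\alpha,\beta\gamma}(\sigma)$. The sign comes from $\mathcal K_\gamma(-1)$. The specialization map from the stalk at $0$ to the fibre at $\overrightarrow{01}$ is Galois equivariant, and its image is fixed by $M_0$. On homology it is induced by the inclusion
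\[
\mathbb C\setminus(D\cup\{1\})\subset\mathbb C\setminus\{0,1,u\},
\]
where $D$ is a small disc containing $0$ and $u$. Up to homotopy this is the inclusion of a subgraph in a graph, so the map is injective. Its image is therefore $\ker(M_0-1)$. In the same way the stalk at $1$ is identified with $\ker(M_1-1)$.

If $v$ is the first basis vector, these two kernels are spanned by $v$ and $B^{-1}v$. So the upper left entries of $g_0$ and $Bg_1B^{-1}$ are $\pm J_{\alpha\gamma,\beta}(\sigma)$ and $J_{\alpha,\beta\gamma}(\sigma)$. By \eqref{fg},
\[
Bf_\sigma(A,A')=(Bg_1B^{-1})\,B\,g_0^{-1},
\]
and the lemma follows on taking upper left entries.
\end{proof}

\subsection{Use of Jacobi sums}
For a root of unity $\alpha\ne1$, write $\alpha=\exp(2\pi i\langle\alpha\rangle)$ with $0<\langle\alpha\rangle<1$. Put
\[
m(\alpha,\beta)=\langle\alpha\rangle+\langle\beta\rangle-\langle\alpha\beta\rangle\in\{0,1\}.
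\]
Let $\tau_i\in\Gal(K/\Q)$ raise the $N$-th roots of unity to the power $i$.

Let $\sigma$ be a geometric Frobenius element at a prime $\mathfrak l\nmid pN$ of $K$, and let $\psi$ be the $N$-th power residue symbol modulo $\mathfrak l$. By the trace formula, $J_{\alpha,\beta}(\sigma)$ is the reduction modulo $\mathfrak p$ of the Jacobi sum
\[
-\sum_{w\ne0,1}\psi(w)^{-N\langle\alpha\rangle}\psi(1-w)^{-N\langle\beta\rangle}.
\]
Weil's theorem on Jacobi sums \cite{Wei52} states that, if $\mathfrak l=(\pi)$ with $\pi\equiv1\pmod{N^2}$, then this sum equals
\begin{equation}\label{weil}
\pm\prod_{i\in(\Z/N\Z)^*}\tau_i^{-1}(\pi)^{m(\alpha^i,\beta^i)} .
\end{equation}

Now fix $j$. Every ray class modulo $pN^2$ contains a prime ideal. So we can choose such a prime element $\pi$ with $\tau_j^{-1}(\pi)\equiv g\pmod{\mathfrak p}$, and with $\pi\equiv1$ modulo each prime above $p$ other than $\tau_j\mathfrak p$. The decomposition group of $\mathfrak p$ is $\{\tau_1,\tau_p\}$. Hence $\tau_i^{-1}(\pi)$ reduces to $g$ for $i=j$, to $g^p$ for $i=pj$, and to $1$ otherwise. We define $\iota_j$ to be the permutation induced by $\Phi_\sigma$ for this $\sigma$.

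To evaluate the multiplier in Lemma \ref{multiplier}, observe that
\begin{align*}
m(\mu^{-1}\nu^{-1},\mu)-m(\mu^{-1},\mu\nu^{-1})
&=\langle\mu^{-1}\nu^{-1}\rangle+\langle\mu\rangle-\langle\mu^{-1}\rangle-\langle\mu\nu^{-1}\rangle\\
&=\ve(\mu,\nu).
\end{align*}
Indeed, both sides change sign when $\mu$ is inverted and are unchanged when $\nu$ is inverted. So we may assume $\langle\mu\rangle,\langle\nu\rangle\le\frac12$. The middle expression is then $\langle\mu\rangle-\langle\nu\rangle-\langle\mu\nu^{-1}\rangle$, which is $-1$ if $\langle\mu\rangle<\langle\nu\rangle$ and $0$ otherwise.

By \eqref{weil}, the multiplier is $\pm g^{\,\ve(\mu^j,\nu^j)+p\,\ve(\mu^{pj},\nu^{pj})}$. If $x$ has type $e$, then $\mu^p=\mu^e$; also $\nu^p=\nu^{\pm1}$. So the multiplier is $\pm(g^{1+ep})^{\ve(\mu^j,\nu^j)}$. This is property (3), and Proposition \ref{moves} is proved. \qed

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s6}

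We shall use two powers of the rotation. Let $e_0=\chi(-1)$, so that $4\mid p-e_0$. Put
\[
L=\frac{p(p^2-1)}4,\qquad\Sigma=\{\lambda+\lambda^{-1}:\lambda\text{ is a nonsquare in }T_{e_0}\}.
\]
Then $|\Sigma|=(p-e_0)/4$, $\Sigma=-\Sigma$ and $\pm2\notin\Sigma$. The integer $L$ is an odd multiple of $(p-e_0)/2$, and it is a multiple of $p+e_0$ and of $2p$. So on the plane with first coordinate $x$ we have
\begin{equation}\label{powers}
\rot^L=-1\ \text{ if }x\in\Sigma,\qquad\rot^{L/2}=\pm1\ \text{ if }x\notin\Sigma .
\end{equation}
For $k=0$ and any $p\ge5$, we write $Y_0^*$ for the set of all nonzero classes. The proof below shows that this agrees with Section \ref{s3}. One has $|Y_0^*|=p(p+3e_0)/4\ge7$.

\begin{proposition}\label{alt}
For admissible $(p,k)$, the group induced by $\Gamma^+$ on $Y_k^*$ contains $\Alt(Y_k^*)$.
\end{proposition}

\begin{proof}
Let $n=|Y_k^*|$. The group induced by $\Gamma^+$ is nontrivial, and it is normal in the group induced by $G$. So it suffices to prove the claim for $G$.

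In cases (I) and (II) we apply Bochert's theorem \cite[Theorem 15.1]{Wie64}: in a doubly transitive group of degree $n$ that does not contain the alternating group, every nontrivial element moves at least $(n-2\sqrt n)/3$ points. Here $n\ge826$, so this bound exceeds $0.3n$.

The element $\rot^{L/2}$ is nontrivial on $Y_k^*$. Indeed $|\Sigma|>13$, so $\Sigma$ contains a good value, and on its conic $t$ is multiplied by a square root of $-1$. By \eqref{powers}, only classes with first coordinate in $\Sigma$ are moved. A plane contains at most $p+1$ points of $X_k(p)$ if $x$ is regular, and at most $2p$ if $x^2=k$. So the number of classes moved is at most $(p+1)^2/16+p/2$ in case (I), and at most $(p+1)^2/16$ in case (II). By \eqref{size} in the first case, and by $n=p(p-3)/4$ in the second, this is less than $0.28n$. The claim now follows from Corollary \ref{two}.

Next let $k=0$ and $p\equiv1\pmod4$. Here we use the $p$-cycle found in \cite{MP18}. With $i^2=-1$, the classes with first coordinate $\pm2$ form the set
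\[
D_1=\{[2,y,y+2i]:y\in\fp\},
\]
and $\rot^{(p^2-1)/4}$ acts on $Y_0^*$ as a $p$-cycle with support $D_1$. Define $D_2,D_3$ likewise for the other coordinates. Every $y\in\fp$ occurs as a second coordinate in $D_1$, and every nonzero point has a coordinate which is good or equal to $\pm2$. So $G$ is transitive on the nonzero classes, by Lemma \ref{sweep}.

A block with more than one element that meets the support of a $p$-cycle must contain that support; otherwise it would have $p$ disjoint translates inside the support. So such a block meeting $D_1$ contains $D_1$, and hence $D_2$ and $D_3$. It is then stable under $\rot$, the $\iota_j$ and the permutations of the coordinates, so it is all of $Y_0^*$. Thus $G$ is primitive and contains a $p$-cycle with $p\le n-3$. By Jordan's theorem \cite[Theorem 13.9]{Wie64} it contains the alternating group.

There remain $k=0$ and $p=7,11,19,23,31,43,47$, which are covered by the computation reported in \cite[\S1]{CGMP20}.
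\end{proof}

Let $\Theta$ be the third derived subgroup of $\Gamma^+$. It is normal in $\Gamma$, and its image is normal in $G$. Since $\Gamma/\Lambda$ is a quotient of $S_3$, we have $\Theta\subset\Lambda'$. By Proposition \ref{alt}, $\Theta$ induces $\Alt(Y_k^*)$.

\begin{proposition}\label{signs}
For admissible $(p,k)$, both $\Theta$ and $\Lambda'$ induce $\mathcal A=\mathcal A(X_k^*(p))$ on $X_k^*(p)$.
\end{proposition}

\begin{proof}
Write $Y=Y_k^*$, and let $H$ be the group induced by $\Lambda$. As $L$ is even, $\rot^L\in\Lambda$. By \eqref{powers} it induces the element of $V^Y$ that equals $v_1=(+,-,-)$ on the classes with first coordinate in $\Sigma$, and is trivial elsewhere.

This function is not constant. For $p>300$, both $\Sigma$ and its complement contain good values. For $k=0$, the value $1\notin\Sigma$ occurs as a coordinate in $X_0^*(p)$, and so does $\lambda+\lambda^{-1}\in\Sigma$ for a generator $\lambda$ of $T_{e_0}$.

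Choose three classes on which the function is not constant, and take its commutator with an element of $H$ that induces a $3$-cycle on them. The result equals $v_1$ on exactly two classes and is trivial elsewhere. Its conjugates under $H$ generate all functions $Y\to\langle v_1\rangle$ with sum zero. The same argument applies to the second coordinate, so $H\supset V_0^Y$.

Since $[V_0^Y,\Alt(Y)]=V_0^Y$, it follows that $H'=\mathcal A$ and that $\mathcal A$ is perfect. Thus $\mathcal A$ lies in every term of the derived series of the group induced by $\Gamma$. As $\Gamma'\subset\Gamma^+$, it lies in the image of $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By Proposition \ref{signs}, $X_k^*(p)$ is a $\Gamma$-orbit. Its complement was bounded in \eqref{size}. It remains to show that $\Theta$ maps onto the product.

A subgroup of a finite product of finite perfect groups which maps onto each pair of factors is the whole product \cite[Lemma 5.2.2]{Rib76}. So consider two distinct admissible pairs $(p,k)$ and $(p',k')$, with sets of classes $Y$ and $Y'$, and suppose that $\Theta$ does not map onto the product of the two groups. The only simple quotient of $V_0^Y\rtimes\Alt(Y)$ is $\Alt(Y)$. By Goursat's lemma, the maps from $\Theta$ onto $\Alt(Y)$ and $\Alt(Y')$ have the same kernel.

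Since $|Y|,|Y'|\ge7$, the resulting isomorphism of alternating groups is induced by a $\Theta$-equivariant bijection $\phi:Y\to Y'$. This bijection is unique, because $\Alt(Y)$ has trivial centralizer. It is therefore equivariant for any group acting on $Y\sqcup Y'$ that preserves both parts and normalizes the image of $\Theta$.

If $p=p'$, then $p>300$, and the graph of $\phi$ is a $G$-invariant subset of $Y\times Y'$. This contradicts Corollary \ref{two}.

If $p<p'$, then $\rot$ has the same cycle lengths on $Y$ and $Y'$. On $Y$ each length is $p$ or is at most $(p+1)/2$. On $Y'$ both lengths $(p'\pm1)/2$ occur. To see this, take for $\lambda$ a generator of either group $T_e$ modulo $p'$, with $(\lambda+\lambda^{-1})^2\ne k'$. The last condition is automatic if $k'=0$, and it can be met if $p'>300$ because $\varphi((p'\pm1)/2)>2$. The value $\lambda+\lambda^{-1}$ is good by Lemma \ref{bad}. It follows that $(p'+1)/2=p$. But then $(p'-1)/2=p-1$ is not a cycle length on $Y$, a contradiction.
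\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The quotient of $V^Y\rtimes\Sym(Y)$ by $\mathcal A(X_0^*(p))$ is $V\times\{\pm1\}$, through the sum of the coordinates and the sign. By Proposition \ref{signs} we need only find the images of the $R_i$ in this quotient. The sign of $R_i$ on $Y$ is $+1$ exactly when $p\equiv3\pmod8$ \cite[\S2]{CGMP20}.

For an involution, two classes that are exchanged contribute nothing to the sum in $V$. A fixed class contributes the element of $V$ by which the involution acts on it. For $R_3$ this element is $(+,-,-)$ if $y=0$, is $(-,+,-)$ if $x=0$, and is trivial otherwise. The number of classes with a given coordinate zero is $0$ if $p\equiv3\pmod4$, and $(p-1)/2$ if $p\equiv1\pmod 4$. It is even in both cases, so the sum vanishes. The same holds for $R_1$ and $R_2$, and this determines the group induced by $\Lambda$.

Finally, $\Lambda$ centralizes $V$, while the six permutations of the coordinates act faithfully on $V$ by conjugation. So the index is $6$.
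\end{proof}

Two questions are left open. We have not treated the levels $k\ne0$ for the finitely many primes $p<300$. Also, the extra moves are used only through the fact that they normalize the action of $\Gamma^+$. The argument therefore gives no useful bound on the lengths of the words in Theorem \ref{t1}, and it says nothing about the conjecture that the Markoff graphs are expanders.

\end{document}
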